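# Saddle connection lengths modulo one on every translation surface

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\omega$ be a translation surface of genus at least two, and let $\ell_1\le \ell_2\le\cdots$ be the lengths of its saddle connections. Write $D_N$ for the discrepancy of $\ell_1,\dots,\ell_N$ modulo one. Uniform distribution means $D_N\to0$.

Chaika and Robertson [CR] proved that $D_N\to0$ for almost every $\omega$, with respect to any ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure. They asked whether this holds for every $\omega$. El-Baz and Huang settled the case of tori in an appendix to [CR]. The strongest later result I know is due to Robertson, with an appendix by Dozier [R]: for every $\omega$, the conclusion holds on $g\omega$ for Haar almost every $g$. Neither almost-everywhere theorem decides the question for a given surface.

We prove three new results.

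**Theorem A.** *For every translation surface, $D_N\to0$ along a set of integers of logarithmic density one. In particular, for every interval $I\subset[0,1)$,*
$$\lim_{N\to\infty}\frac1{\log N}\sum_{n\le N}\frac{1_I(\ell_n \bmod 1)}{n}=|I|.$$

**Theorem B.** *For every Veech surface, $D_N\to0$.*

**Theorem C.** *For every $\omega$, the set of $g\in \mathrm{SL}_2(\mathbb R)$ for which the lengths on $g\omega$ are not uniformly distributed has Hausdorff dimension at most $2$.*

Theorem A answers the question of [CR] for all surfaces, up to a set of scales of density zero. I do not remove this exceptional set in general. The known asymptotic for the *number* of saddle connections on an arbitrary surface [EMM] also requires logarithmic averaging. Theorem B answers the question completely for Veech surfaces. Theorem C strengthens the main theorems of [CR] and [R].

Theorem A rests on a classification of invariant measures on a torus bundle over the orbit closure (Theorem D below). Passing to a nonlinear lift of a horocycle follows Elkies and McMullen [ElM]. Section 4 adapts the exponential drift of Benoist and Quint [BQ] and the stopping times of Eskin and Mirzakhani [EMir]. The proofs of Theorems B and C do not use the classification.

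## 2. Background

Put $G=\mathrm{SL}_2(\mathbb R)$ and $a_t=\operatorname{diag}(e^t,e^{-t})$. Let $u_s$ and $\bar u_s$ be the upper and lower unipotent matrices, and $r_\theta$ the rotations. Put $A=\{a_t\}$, $U=\{u_s\}$, $P=AU$ and $\bar P=A\{\bar u_s\}$. Write $e(t)=e^{2\pi it}$. Saddle connections are oriented. We identify them with their holonomy vectors, counted with multiplicity.

Fix a surface $\omega_0$ of area one. We will treat all real frequencies, so this normalization loses nothing.

**(F1)** The number of saddle connections of length at most $R$ is $\asymp R^2$ [M]. The number of bounded length on a varying surface is $O_\epsilon(\mathrm{sys}^{-1-\epsilon})$, where $\mathrm{sys}$ is the shortest length. Moreover $\sup_{t\geq 0}\int \mathrm{sys}(a_tr_\theta\omega_0)^{-2+\epsilon}d\theta<\infty$ for small $\epsilon>0$ [EMas]. The same holds with $u_s$ in place of $r_\theta$, for $s$ in a bounded interval.

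**(F2)** The orbit closure $\mathcal M$ of $\omega_0$ carries an ergodic $G$-invariant probability measure $m$ in the Lebesgue class. Locally $\mathcal M$ is the area-one locus in $\mathsf T\times\mathsf T$, with coordinates $x=[\operatorname{Re}\omega]$ and $y=[\operatorname{Im}\omega]$. Here $\mathsf T$ is a flat subbundle of $H=H^1(X,\Sigma;\mathbb R)$, where $X$ is the surface and $\Sigma$ is its set of zeros. For every probability density $\chi\in C_c(\mathbb R)$,
$$\frac1T\int_0^T\!\!\int\chi(s)\,\delta_{a_tu_s\omega_0}\,ds\,dt\longrightarrow m$$
[EMir, EMM]. There is $c>0$ with $\int\sum_vf(v)\,dm=c\int f$ for all $f\in C_c(\mathbb R^2)$ [V].

We delete the self-crossing locus of $\mathcal M$, which is closed, invariant and null. We then pass to a connected finite manifold cover whose monodromy group $\Gamma$ has connected Zariski closure. Lemma 1 below shows that the lifted measure is $A$-ergodic. Hence (F2) persists, since any limit is $A$-invariant and absolutely continuous. The group $\Gamma$ acts trivially on $H_0=\ker(H\to H^1(X;\mathbb R))$.

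Fibres along $G$-orbits are identified by parallel transport. We use the continuous norm $\|\eta\|_\omega=\sup_v|\eta(v)|/|v|$ of [AGY] and the norms it induces. Thus $\|x\|_\omega,\|y\|_\omega\le1$ and
$$\|g\|^{-1}\|\eta\|_\omega\le\|\eta\|_{g\omega}\le\|g\|\,\|\eta\|_\omega. \tag{1}$$
The intersection form is $\langle\cdot,\cdot\rangle$.

**(F3)** The Lyapunov exponents $1$ and $-1$ of $H$ are simple, with Oseledets lines $\mathbb Ry$ and $\mathbb Rx$. All other exponents have modulus at most some $\lambda_2<1$ [Fo1].

**(F4)** The bundle $\mathsf T$ is defined over a totally real number field $\mathbf k$. Let $\mathsf T_\iota$ be its Galois conjugates and $V_\iota$ their images in $H^1(X;\mathbb R)$. The $V_\iota$ are simple and symplectic, and $V=\bigoplus V_\iota$ is a rational, flat, symplectic direct summand [W, AEM, EFW]. It has no zero exponent [Fi]. Let $q:H\to V$ be the projection and $V_{\mathbb Z}=q(H_{\mathbb Z})$.

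**(F5)** The algebraic hull of the $G$-cocycle on $H^1(X;\mathbb R)$ is reductive. It equals the stabilizer of the plane $\mathbb Rx+\mathbb Ry$ in the Zariski closure of monodromy. The hull on $\mathsf T_\iota$ is the full group preserving the intersection form, fixing $\mathsf T_\iota\cap H_0$ pointwise and, for $\iota=\mathrm{id}$, preserving that plane [EFW, Theorems 1.1 and 1.2].

On our cover the first hull is connected, because the monodromy closure is connected and surjects onto the simply connected algebraic group $\mathrm{Sp}(V_{\rm id})$. Hence $H^1(X;\mathbb R)$ and its flat quotients are sums of *strongly irreducible* $G$-invariant subbundles: those with no measurable invariant finite family of proper nonzero subspaces.

For a rational flat quotient $B$ of $H$, let $E_B=B/B_{\mathbb Z}$ be the associated torus bundle over $\mathcal M$. Its points are written $z=(\omega,\xi)$, and $\|\cdot\|_z$ means $\|\cdot\|_\omega$. The fibre measures of a measure $\nu$ on $E_B$ are written $\nu_\omega$. Let $B^s$ and $B^u$ be the sums of the negative and of the positive Oseledets spaces.

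**(F6)** Let $\nu$ be an ergodic $A$-invariant probability measure on $E_B$ projecting to $m$. If its leafwise measures along $B^s$ are Dirac masses, then its fibre entropy is zero. If its fibre entropy is zero and $B$ has no zero exponent, then $\nu_\omega$ has pointwise dimension zero almost everywhere.

This is Ledrappier–Young theory [LY] for stationary random diffeomorphisms [QQX, LX]. To apply it, induce an ergodic time-$t_0$ map on a small relatively compact chart. The return matrices have integrable log-norm by (1) and Kac's lemma.

We use the standard properties of leafwise measures [EL]. A *Lusin set* is a compact set of measure close to one on which the measurable objects under discussion are continuous. By Mautner's lemma, an ergodic $P$-invariant probability measure is $A$-ergodic.

**Theorem D.** *There are countably many pairs $(N,\sigma_0)$, with $N\ge1$ an integer and $\sigma_0$ a continuous $G$-equivariant section of $E_V$, with the following property. Every ergodic $P$-invariant probability measure $\nu$ on $E_H$ projecting to $m$ satisfies one of these alternatives:*

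1. *$\nu$ is invariant under translation of the fibres by $\mathbb Rx+\mathbb Ry$;*
2. *for one of the pairs, $Nq(\xi)=\sigma_0(\omega)$ almost everywhere.*

### Hopf's argument

Call two area-one points $\omega,\omega'$ of a small chart an *unstable pair* if $y=y'$, and a *stable pair* if $x=x'$. Put $\omega_t=a_{-t}\omega$ in the first case and $\omega_t=a_t\omega$ in the second, and likewise for $\omega'$.

For an unstable pair, $\langle x'-x,y\rangle=0$. By (F3), $e^{-t}(x'-x)$ has norm at most $e^{-(1-\lambda_2)t+o(t)}$ at $\omega_t$. Stable pairs are symmetric. Put $c_0=(1-\lambda_2)/4$. For almost every pair and all large $t$,
$$\text{the periods of }g\omega_t\text{ and }g\omega'_t\text{ differ by at most }e^{-c_0t}\quad\text{whenever }\|g\|\le2e^{c_0t}. \tag{2}$$

We extend $A$-equivariant objects to surfaces of any area by scale invariance. They are then unchanged when $x$ and $y$ are rescaled separately.

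**Lemma 1.** *A measurable $A$-equivariant section of a flat bundle with countable fibres is almost everywhere equal to a flat section.*

*Proof.* For almost every pair, both orbits spend more than half their time in some Lusin set. They therefore visit it simultaneously at arbitrarily large times. By (2), the section takes the same value at the two points. So in a chart it is almost everywhere independent of $x$ and also of $y$. It is thus almost everywhere constant there. ∎

## 3. Expansion

The next lemma follows Furstenberg and Guivarc'h–Raugi; compare [EMat]. Let $\Pi_t$ denote parallel transport from $\omega$ to $a_t\omega$.

**Lemma 2.** *A strongly irreducible summand $F$ has a measurable splitting $F=L\oplus L'$, with $L\ne0$ invariant under $P$ and $L'$ invariant under $\bar P$. Writing $\pi:F\to L$ for the projection, the following hold.*

*(a) $P$ preserves a measurable conformal structure on $L$.*

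*(b) For suitable Lusin sets $K$, we have $\|\Pi_t|_{L'}\|=o(\|\Pi_t|_L\|)$ as $t\to\infty$, uniformly when $\omega,a_t\omega\in K$.*

*(c) For almost every $\omega$,*
$$\lim_{\kappa\to0}\ \sup_{\|\eta\|_\omega=1}\big|\{s\in[0,1]:\|\pi(u_s\omega)\eta\|_\omega<\kappa\}\big|=0.$$

*Proof.* Since $P$ is amenable, there is a $P$-equivariant family of probability measures $\mu_\omega$ on $\mathbb P(F_\omega)$. We claim that $\mu^\circ_\omega=\frac1{2\pi}\int\mu_{r_\theta\omega}\,d\theta$ charges no proper subspace.

Otherwise, take the least dimension of a charged subspace, and let $M(\omega)$ be the largest mass of a subspace of that dimension. For fixed $Y$, the function $g\mapsto\mu^\circ_{g\omega}(Y)$ is a Poisson integral. So $M$ is bounded and subharmonic on Teichmüller discs. Since $m$ is invariant and ergodic, $M$ is constant. By the maximum principle, the finite family of maximizing subspaces is $G$-invariant. This contradicts strong irreducibility.

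Hence $\bar\mu_\omega=\int_0^1\mu_{\bar u_r\omega}\,dr$ charges no proper subspace either. By Lebesgue differentiation, almost everywhere
$$\bar\mu_{a_{-t}\omega}=\int_0^1\mu_{\bar u_{e^{-2t}r}\omega}\,dr\longrightarrow\mu_\omega .$$
Take a Lusin set on which this convergence is uniform. Let $\Pi$ be any limit of maps $\Pi_t/\|\Pi_t\|$ with $t\to\infty$ and both endpoints in this set. Then $\Pi$ sends $\bar\mu$ at its source to $\mu$ at its target. So its image is the span $L$ of the support of $\mu$, and $\mu$ charges no proper subspace of $L$. Such a measure has compact stabilizer in $\mathrm{PGL}(L)$ and canonically determines a conformal structure. This proves (a).

Apply the same argument to $F^*$ and $\bar P$, with time reversed. It gives a $\bar P$-invariant bundle $L'$ which, after shrinking the Lusin set, is the kernel of every limit $\Pi$. It also shows that each $\eta\ne0$ lies outside $L'(u_s\omega)$ for almost every $s$.

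Taking $\eta\in L$ gives $L\not\subset L'$ almost everywhere. By (a), each limit $\Pi$ is then injective on $L$. This gives the splitting and (b). Statement (c) follows by compactness of the unit sphere. ∎

In particular, $L$ grows at the top exponent of $F$, and so does any given $\eta\neq0$ along $a_tu_s\omega$ for almost every $s$.

On $E_V$, let $d(\omega,\xi)$ be the least norm of a lift of $\xi$. Like the norm, it satisfies (1). Let $3\lambda>0$ be the least top exponent of a strongly irreducible summand of $V$. We now construct Margulis functions for the zero section.

**Lemma 3.** *Given $\epsilon\in(0,1)$, there are $\tau\ge1$, constants $\alpha,b,\kappa,\delta>0$, and a relatively compact open set $O\subset\mathcal M$ with $m(O)>1-\epsilon$, such that the following hold when $d(z)>0$. First,*
$$\int_0^1d(a_\tau u_sz)^{-\alpha}ds\le\theta(\omega)\,d(z)^{-\alpha}+b, \tag{3}$$
*where $\theta=e^{-\alpha\lambda\tau}$ on $O$ and $\theta=e^{2\alpha\tau}$ elsewhere. Second, the functions*
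$$h=\alpha^{-1}\log(1+\kappa d^{-\alpha}),\qquad \Delta=(h\circ a_\tau-h)/\tau$$
*satisfy $|\Delta|\le1$ and*
$$\int_0^1\Delta(u_sz)\,ds\le2\epsilon-\lambda\,1_{d(z)<\delta}+2\cdot1_{\omega\notin O}. \tag{4}$$

*Proof.* By Lemma 2 and (1), for large $\tau\ge1/\epsilon$ the open set on which
$$\inf_{\eta\in V\setminus0}\int_0^1\log\frac{\|\eta\|_{a_\tau u_s\omega}}{\|\eta\|_\omega}\,ds>2\lambda\tau$$
has measure greater than $1-\epsilon$. Choose $O$ inside it. The logarithm is bounded by $2\tau$ in modulus. So for small $\alpha$, the mean of the ratio raised to the power $-\alpha$ is at most $e^{-\alpha\lambda\tau}$ on $O$.

If $\omega\in O$ and $d(z)$ is small, the shortest lift remains shortest at $a_\tau u_s\omega$. In all other cases use (1). This proves (3).

The function $h$ is a 1-Lipschitz function of $\log d$. Hence $|\Delta|\le1$, and $|h(u_sz)-h(z)|\le1$ for $s\in[0,1]$. Choose $\kappa$ with $\log(1+\kappa b)\le\alpha$. Jensen's inequality gives
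$$\int_0^1h(a_\tau u_sz)\,ds-h(z)\le\frac1\alpha\log\frac{1+\kappa\theta d^{-\alpha}+\kappa b}{1+\kappa d^{-\alpha}}.$$
Over $O$ the right side is at most $1$, and it tends to $-\lambda\tau$ as $d\to0$. This gives (4). ∎

**Lemma 4.** *Let $\nu$ be an ergodic $P$-invariant probability measure on $E_V$ over $m$, with zero fibre entropy. Then $\nu_\omega$ is uniform on a finite set, of constant cardinality.*

*Proof.* By ergodicity it suffices to find atoms. Suppose there are none. Let $\rho_\omega$ be the law of the difference of two independent $\nu_\omega$-distributed points. This family is $P$-equivariant and has no mass at zero.

Choose $\epsilon$ in Lemma 3 so that $\int\log\theta\,dm<0$. Then choose $M$ with $\int\log(\theta+(b+1)/M)\,dm<0$. Given $\beta>0$, obtain $\rho'_\omega$ from $\rho_\omega$ by deleting a neighbourhood of zero of mass at most $\beta$.

Let $g_j$ be the product of $j$ independent steps $a_\tau u_s$, with $s$ uniform in $[0,1]$. Take $\omega\sim m$ independently, and put
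$$Z_j=1+\int d(g_jz)^{-\alpha}\,d\rho'_\omega(z).$$
The process $\log Z_j$ is nonnegative and has bounded increments. So (3) and Jensen's inequality give
$$0\le\liminf_n\frac1n\,\mathbb E\log\frac{Z_n}{Z_0}\le\liminf_n\frac1n\sum_{j<n}\mathbb E\log\Big(\theta(g_j\omega)+\frac{b+1}{Z_j}\Big).$$
Hence for some $j$ we have $\Pr(Z_j\le M)\ge c_1$, with $c_1>0$ independent of $\beta$. Since $g_j\omega\sim m$, the set of $\omega$ satisfying
$$\rho_\omega(d<r)\le Mr^\alpha+\beta\quad\text{for all }r>0$$
has measure at least $c_1$. These sets decrease as $\beta\downarrow0$. On their intersection $\nu_\omega$ has finite $\alpha/2$-energy, and so positive dimension. This contradicts (F6). ∎

## 4. Nontrivial stable measures give translation invariance

**Proposition 5.** *Let $\nu$ be an ergodic $P$-invariant probability measure on $E_B$ over $m$. If its leafwise measures along $B^s$ are not Dirac masses, then $\nu$ is invariant under translation by a nonzero rational flat subbundle of $B$.*

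*Proof.* The quotient of $B$ by the image of $H_0$ splits as $F_0\oplus F_1\oplus\dots\oplus F_k$. Here $F_0$ has only zero exponents, and the other summands are strongly irreducible with positive top exponent. We use that the spectrum of each summand is symmetric, since $a_t$ is conjugate to $a_{-t}$.

All exponents of $H_0$ vanish, so the quotient map is injective on $B^s$ and on $B^u$. The bundles $L_i\subset F_i$ of Lemma 2 therefore lift to $P$-invariant subbundles of $B^u$. Write $\pi_i:B\to L_i$ for the projections, and $\eta_i$ for the image of $\eta$ in $F_i$.

For nonempty $I\subset\{1,\dots,k\}$, put $L_I=\bigoplus_{i\in I}L_i$. By recurrence, $L_I$ contains no nonzero lattice vector. Let $\mu^I_z$ be the leafwise measures along $L_I$. They are $P$-equivariant up to scalars. On a conull set they satisfy
$$\mu^I_{z+w}\propto\mu^I_z(\,\cdot+w)\qquad(w\in L_I). \tag{5}$$
We will show that, for some $I$, the closed group
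$$S_I(z)=\{w\in L_I:\mu^I_z(\,\cdot+w)\propto\mu_z^I\}$$
is nontrivial on a set of positive measure. Suppose instead that all these groups are trivial almost everywhere.

**Step 1: pairs of points.** Choose $t_0\in(0,1]$ such that $a=a_{t_0}$ is ergodic. Take a measurable partition $\mathcal A$ subordinate to the $B^s$-leaves, with bounded atoms, such that $a^n\mathcal A$ increases to the partition into points.

Let $z+W(z)$ be the affine span of the conditional measure $\nu_z^{\mathcal A}$. Then $W(z)\subset W(az)$. By invariance of $\nu$, equality holds almost everywhere. By hypothesis $W\ne0$.

The measure $\nu^{\mathcal A}_z$ charges no proper affine subspace of $z+W(z)$. Indeed, let $M(z)<1$ be the largest mass of such a subspace. At almost every point of a charged subspace, martingale convergence gives $M(a^{-n}z)\to1$. This contradicts recurrence.

Sample $z\sim\nu$, and then $z'=z+\eta\sim\nu_z^{\mathcal A}$. The pair $(z,z')$ is exchangeable. Independently choose $n$ uniformly in $\{N+1,\dots,2N\}$, and set $\hat z=a^nz$ and $\hat z'=a^nz'$. Each of these two points has law $\nu$ and is independent of $n$.

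**Step 2: a stopping time.** For small $\gamma>0$, define a norm on $B^s$ by
$$\|w\|'_z=\sum_{j\ge0}e^{\gamma j}\|w\|_{a^jz}.$$
Then $\|w\|'_{az}\le e^{-\gamma}\|w\|'_z$. For $s\in[0,1]$, let $t=t(\hat z,s,n)$ be the least integer $t\ge0$ such that
$$Q(n,t):=\max\big\{\|w\|_{a^tu_s\hat z}:\ w\in W(\hat z),\ \|w\|'_{a^{-n}\hat z}\le1\big\}\ge1 .$$
This time is the same for $\hat z$ and $\hat z'$. We have
$$Q(n+1,t)\le e^{-\gamma}Q(n,t),\qquad Q(n,t+1)\le e\,Q(n,t).$$
Consequently $t\ge\gamma N-1$. Also, for fixed $(\hat z,s)$, each finite value of $t$ arises from at most $1+1/\gamma$ values of $n$.

Take $s$ uniform in $[0,1]$. Since $\eta\in B^s$, we have $\|\eta\|_{\hat z}\asymp\max_{i\ge1}\|\eta_i\|_{\hat z}$ when $\hat z$ is in a Lusin set. Also $\|\eta\|_{\hat z}\ge e^{-2N}\|\eta\|_z$. Lemma 2 then shows that $t\le CN$ with probability $1-o(1)$, for a fixed $C$. Summing over the possible values of $t$ gives, for every measurable set $Z$,
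$$\Pr(a^tu_s\hat z\in Z)\le C'\nu(Z)+o(1). \tag{6}$$
The same bound holds for $\hat z'$.

At the endpoint $a^tu_s\hat z$, the norm of $\eta$ is at most $e\|\eta\|'_z$. It is also at least $|\phi(\eta)|$, for a linear form $\phi$ on $W(z)$ which depends only on $(z,n,s)$ and has $\|\cdot\|'_z$-norm at least one. By Step 1, this endpoint norm is bounded above and below in probability, uniformly in $N$.

**Step 3: comparing two futures.** Choose $s_1,\dots,s_{2^k}$ independently. Let $z_j$ and $z_j'=z_j+\eta$ be the corresponding endpoints. Write $\pi_i^j$ for $\pi_i$ at $u_{s_j}\hat z$. Since $L_i$ is $U$-invariant, the image of $\pi_i^j$ does not depend on $j$.

For all large $N$, the following hold together with positive probability, with constants independent of $N$.

1. The points $\hat z$, $u_{s_j}\hat z$, $z_j$ and $z_j'$ lie in a fixed Lusin set $K$. On $K$, relation (5) holds and all the $S_I$ are trivial.
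2. $\|\eta\|_{z_j}\asymp1$.
3. $\|\pi_i^j\eta\|_{\hat z}\asymp\|\eta_i\|_{\hat z}$, and $\|\pi_i^j\eta-\pi_i^{j'}\eta\|_{\hat z}\gg\|\eta_i\|_{\hat z}$ for $j\ne j'$.
4. $\|\eta-\sum_i\pi_i^j\eta\|_{z_j}=o(1)$.

Items 1 and 2 come from Step 2. The first part of item 3 is Lemma 2(c). For its second part, write
$$\pi_i^j\eta-\pi_i^{j'}\eta=\pi_i^j(\eta-\pi_i^{j'}\eta).$$
At $\hat z$ the vector $\eta_i$ is stable and $\pi_i^{j'}\eta$ is unstable. Their difference in $F_i$ therefore has norm $\gg\|\eta_i\|_{\hat z}$. Now apply Lemma 2(c) conditionally on $s_{j'}$.

For item 4, split $\eta$ into Oseledets components at $u_{s_j}\hat z$. The components with nonpositive exponent grow subexponentially. They are negligible compared with $\max_i\|\pi_i^j\eta\|_{z_j}$. By Lemma 2(b) and item 3, so is the unstable part of $\eta-\sum_i\pi_i^j\eta$. That maximum is bounded, by items 1 and 2.

Choose one such outcome for each $N$. Pass to a subsequence on which $z_j\to\bar z_j$ and $\eta$, viewed at $z_j$, converges to a vector $w_j$. Then $w_j$ is a nonzero vector of $\bigoplus L_i$, and both $\bar z_j$ and $\bar z_j+w_j$ lie in $K$. By pigeonhole, two of these vectors, say $w_1$ and $w_2$, have the same set $I$ of nonzero components.

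For $i\in I$ and $j=1,2$, conformality and item 3 give
$$\|w\|_{z_j}\asymp\|w\|_{\hat z}\big/\|\eta_i\|_{\hat z}\qquad(w\in L_i).$$
So parallel transport of $L_I$ from $z_1$ to $z_2$ is uniformly bi-Lipschitz. Let $\Pi$ be a subsequential limit. The second part of item 3 gives $w_2\ne\Pi w_1$.

Equivariance and continuity on $K$ give
$$\Pi\mu^I_{\bar z_1}\propto\mu^I_{\bar z_2},\qquad \Pi\mu^I_{\bar z_1+w_1}\propto\mu^I_{\bar z_2+w_2}.$$
By (5), $0\ne w_2-\Pi w_1\in S_I(\bar z_2)$. This contradicts the choice of $K$.

**Step 4: a rational subbundle.** By ergodicity, some $S=S_I$ is nontrivial almost everywhere. Since $a_{-t}$ contracts $L_I$, recurrence shows that $S(z)$ is connected and preserves $\mu_z^I$ exactly. Indeed, otherwise the shortest vector outside its identity component would tend to zero, or the norm of its logarithmic scaling character would tend to infinity.

Let $Y(z)$ be the smallest rational subspace containing $S(z)$. Consider the finitely many values of $Y$ of largest $\nu_\omega$-probability. By Lemma 1 they form a flat family. Each is $\Gamma$-invariant, by Zariski connectedness. By ergodicity, $Y$ is almost everywhere a single flat subbundle.

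Let $v$ be an integral linear form not vanishing on $Y$. It then does not vanish on $S(z)$. Choose $w(z)\in S(z)$ measurably, constant along $L_I$-leaves, with $v(w(z))=1/2$. The map $z\mapsto z+w(z)$ preserves $\nu_\omega$ and negates the character $e(v(\xi))$. Thus $\widehat{\nu_\omega}(v)=0$ for every such $v$, so $\nu$ is $Y$-invariant. ∎

## 5. Atomic measures and the proof of Theorem D

Let $\nu$ be as in Theorem D. Let $Y\subset H$ be the largest rational flat subbundle under which $\nu$ is invariant.

Suppose $q(Y)\ne0$. A nonzero rational vector of $V$ has a nonzero component in $V_{\rm id}$. So $Y$ surjects onto the simple bundle $V_{\rm id}$ and has exponents $\pm1$. By (F3) it contains $x$ and $y$. This is alternative 1.

Suppose now that $q(Y)=0$. By maximality of $Y$, Proposition 5 and (F6), the image of $\nu$ on $E_{H/Y}$ has zero fibre entropy. So does its factor $\nu_V$ on $E_V$. By Lemma 4, $\nu_V$ is carried by a $P$-equivariant family of $n$-point sets $\sigma(\omega)$. Let $\tilde\sigma(\omega)\subset V$ be the discrete set of all their lifts. We prove alternative 2 in four steps.

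**Step 1: behaviour along pairs.** *For almost every unstable or stable pair, every $\xi'\in\tilde\sigma(\omega')$ admits $\xi\in\tilde\sigma(\omega)$ with $\|\xi'-\xi\|_{\omega_t}\to0$.*

Apply Lemma 3 with $\epsilon=\lambda/(16n)$. Choose a Lusin set $K\subset O$ for $\sigma$ with $m(K)>1-\epsilon$. Call $\omega$ *good* if
$$\frac1T\int_0^T\!\!\int_0^11_{K^c}(a_ru_s\omega)\,ds\,dr<\epsilon\qquad\text{for all }T\ge T_0 .$$
For large $T_0$, the good points have measure greater than $3/4$. By Birkhoff's theorem, the times $t$ at which $\omega_t$ and $\omega'_t$ are both good have gaps $o(t)$.

Take such a time $t$, large, and put $T=c_0t$. By (2) and continuity on $K$, the point $\xi'$ is within $\delta$ of $\sigma(\omega)$, in the metric at $a_ru_s\omega_t$, for a proportion at least $1-2\epsilon$ of $(r,s)\in[0,T]\times[0,1]$. Hence for some $\xi\in\sigma(\omega)$, the point $z=(\omega_t,\xi'-\xi)$ satisfies $d(a_ru_sz)<\delta$ for a proportion at least $1/(2n)$.

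If $d(z)>0$, integrate (4) over the points $a_ru_sz$. The extra horocycle average shifts $s$ by at most $e^{-2r}$, which costs $O(1)$ in total. Telescoping gives
$$-h(z)-O(1)\le T\Big(4\epsilon-\frac{\lambda}{2n}\Big)=-\frac{\lambda T}{4n}.$$
So the distance from $\xi'$ to $\tilde\sigma(\omega)$ at $\omega_t$ is exponentially small at these times. By (1) and the bound on the gaps, it is exponentially small at all large times.

By (1) and the ergodic theorem, distinct points of $\tilde\sigma(\omega)$ are $e^{-o(t)}$-separated at $\omega_t$. The nearest point is therefore eventually constant. This proves the claim.

For an unstable pair we have $\|y\|_{\omega_t}\le e^{-t}$. Evaluating at returns to a compact set gives $\langle\xi'-\xi,y\rangle=0$. Thus, locally and almost everywhere, the countable set $\langle\tilde\sigma(x,y),y\rangle$ depends only on $y$. Stable pairs show that $\langle\tilde\sigma(x,y),x\rangle$ depends only on $x$. Applying $u_1$ shows that $\langle\tilde\sigma(x,y),x+y\rangle$ depends only on $x+y$.

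**Step 2: a functional equation.** In a chart, choose a measurable scale-invariant branch $\zeta(x,y)\in\tilde\sigma(x,y)$. By countability, there are measurable functions $\psi_1,\psi_2,\psi_3$ and a set $Z\subset\mathsf T\times\mathsf T$ of positive measure on which
$$\langle\zeta,x\rangle=\psi_1(x),\qquad\langle\zeta,y\rangle=\psi_2(y),\qquad\psi_1(x)+\psi_2(y)=\psi_3(x+y).$$
We argue as in the Blum–Luby–Rubinfeld linearity test. Take a product of cubes in which $Z$ has density greater than $0.999$. For each small $w\in\mathsf T$, both $(x+w,y)$ and $(x,y+w)$ lie in $Z$ for at least $99\%$ of the pairs $(x,y)$. For those pairs,
$$\psi_1(x+w)-\psi_1(x)=\psi_2(y+w)-\psi_2(y).$$
So there is a number $\phi(w)$ to which each side is equal for at least $98\%$ of its arguments. The function $\phi$ is measurable. For small $w,w'$, comparing the increments at $x$ and $x+w$ gives $\phi(w+w')=\phi(w)+\phi(w')$. Hence $\phi$ is the restriction of a linear form $\phi\in\mathsf T^*$.

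By Fubini's theorem, $\psi_1(x)-\phi(x)$ and $\psi_2(y)-\phi(y)$ are both constant on a positive-measure subset of $Z$. A function homogeneous of degree one cannot equal a nonzero constant on a set of positive measure. So on a set of positive measure,
$$\langle\zeta,x\rangle=\phi(x),\qquad\langle\zeta,y\rangle=\phi(y). \tag{7}$$

**Step 3: $\phi$ is defined over $\mathbf k$.** Let $j:V\to\mathsf T^*$ be the map $\xi\mapsto\langle\xi,\cdot\rangle$, and put $\mathsf D=j(V_{\mathbb Z})$. By (7) and ergodicity, for $\nu_V$-almost every point and each lift $\xi$ of it, there is $\phi'\in\Gamma\phi+\mathsf D$ such that $j\xi-\phi'$ vanishes at $x$ and $y$. This $\phi'$ is unique, because almost every $x$ avoids the kernels of countably many nonzero forms.

The resulting classes form a finite $A$-equivariant subset of the countable set $(\Gamma\phi+\mathsf D)/\mathsf D$. By Lemma 1 this subset is flat. So a finite-index subgroup $\Gamma'\subset\Gamma$ satisfies $\gamma\phi-\phi\in\mathsf D$ for all $\gamma\in\Gamma'$.

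Apply a $\mathbf k$-linear projection $\mathbb R\to\mathbf k$ to the coordinates of $\phi$. The result $\phi_{\mathbf k}$ solves the same equations, so $\phi-\phi_{\mathbf k}$ is $\Gamma'$-invariant. Its value at $x$ is then a function on a finite cover of $\mathcal M$ that $a_t$ multiplies by $e^t$. By recurrence it vanishes. Thus $\phi$ is defined over $\mathbf k$, and there are only countably many possibilities for it.

**Step 4: the section.** First suppose $\dim V=2$, so that $\mathbf k=\mathbb Q$. Then (7) determines a vector $\zeta_\phi(\omega)\in V$, continuous in $\omega$ and constant along $G$-orbits. Each form $\gamma\phi-\phi$ is rational and vanishes on $\mathsf T\cap H_0$, so it lies in $\mathbb Q\mathsf D$. These forms fall into finitely many classes modulo $\mathsf D$. Choose $N$ with $N(\gamma\phi-\phi)\in\mathsf D$ for all $\gamma\in\Gamma$. Then $\sigma_0=N\zeta_\phi \bmod V_{\mathbb Z}$ is a continuous $G$-equivariant section, and $N\xi=\sigma_0(\omega)$ almost everywhere.

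Now suppose $\dim V>2$. The intersection form gives an injection $\mathbf j:V\to\bigoplus_\iota\mathsf T_\iota^*$. Write $\boldsymbol\phi$ for the tuple of Galois conjugates of $\phi$. With $\xi$ and $\phi'$ as in Step 3, put
$$\Theta(z)=\mathbf j\xi-\boldsymbol\phi'.$$
This is independent of the lift and is $P$-equivariant. It lies in the affine subspace $\mathbf jV-\boldsymbol\phi$, which is flat because $\Gamma$ acts trivially on $H_0$.

By stationarity and (1), $\Theta(z)$ grows subexponentially along $a_tu_s\omega$ for almost every $s$. By Lemma 2 and (F4), at most one element of the affine subspace does so. The property concerns almost every geodesic ray in the Teichmüller disc, so it is $G$-invariant. Hence $\Theta$ is a $G$-equivariant section over $\mathcal M$, and the algebraic hull fixes it.

Since $\dim V>2$, either $\mathbf k\neq\mathbb Q$ or $\dim V_{\rm id}>2$. By (F5), for some $\iota$ the hull on $\mathsf T_\iota$ contains the maps $w\mapsto w+\beta(w)w_0$ for a fixed nonzero form $\beta$ and all $w_0\in\mathsf T_\iota\cap H_0$. So the $\iota$-component of $\Theta$ vanishes on $\mathsf T_\iota\cap H_0$.

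By Galois conjugation, $\phi$ vanishes on $\mathsf T\cap H_0$. Thus $\boldsymbol\phi\in\mathbf j(V_{\mathbb Q})$, and the affine subspace contains $0$. Uniqueness gives $\Theta=0$, so $\xi$ is rational. By ergodicity there is a fixed $N$ with $N\xi=0$ in $E_V$ almost everywhere. This proves Theorem D. ∎

## 6. Proof of Theorem A

### Unfolding

Fix $p\in\mathbb R$, probability densities $\chi,f_1\in C_c(\mathbb R)$, and a nonnegative $f_2\in C_c(0,\infty)$. For $v=(v_1,v_2)$ put
$$f(v)=f_1(v_1/v_2)f_2(v_2),\qquad \psi(v)=v_1^2/v_2,\qquad \xi_s(v)=p\,\frac{v_2-sv_1}{\sqrt{1+s^2}}.$$
Summing over the saddle connections of $\omega_0$, define
$$S(R)=R^{-2}\sum_v\chi(-v_1/v_2)\,f_2(v_2/R)\,e(p|v|).$$
Let $L=Re^{-t}$. As $t,R\to\infty$, a change of variables and (F1) give
$$S(R)=\int\chi(s)\,L^{-2}\sum_vf(a_tu_sv/L)\,e(p|v|)\,ds+o(1). \tag{8}$$
We have $(1+s^2)|v|^2=(v_2-sv_1)^2+(v_1+sv_2)^2$. Expanding the square root gives, uniformly over the contributing terms,
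$$p|v|=\xi_s(v)+\frac{pRe^{-4t}}{2(1+s^2)^{3/2}}\big(\psi(a_tu_sv/L)+o(1)\big). \tag{9}$$

In this section take $R=e^t$, so that $L=1$. Let $x_0,y_0$ be the periods of $\omega_0$. Regard $\xi_s$ as the class $p(y_0-sx_0)/\sqrt{1+s^2}$ in $H$. Put $z(s)=u_s(\omega_0,\xi_s)\in E_H$, and let $\mu_t$ be the law of $a_tz(s)$ when $s$ has density $\chi$. Define
$$\hat f(\omega,\xi)=\sum_{v\text{ on }\omega}f(v)\,e(\xi(v)).$$
By (8) and (9), $S(e^t)=\mu_t(\hat f)+o(1)$.

We also have
$$\xi_s'=-p(1+s^2)^{-3/2}(x_0+sy_0). \tag{10}$$
So for bounded $r$,
$$a_tz(s+e^{-2t}r)\ \text{ and }\ u_ra_tz(s)\ \text{ lie in the same fibre, at distance }O(e^{-3t}). \tag{11}$$

Let $\nu$ be a limit of $T^{-1}\int_0^T\mu_t\,dt$ along a sequence $T\to\infty$. By (F2) and (11), it is a $P$-invariant probability measure over $m$.

### Excluding the second alternative

**Lemma 6.** *If $p\ne0$, then $\nu\{Nq(\xi)=\sigma_0(\omega)\}=0$ for each pair $(N,\sigma_0)$ of Theorem D.*

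*Proof.* Suppose this measure is $\beta>0$. The map $(\omega,\xi)\mapsto(\omega,Nq\xi-\sigma_0(\omega))$ is continuous and equivariant. It sends $z(s)$ to $\zeta(s)=u_s(\omega_0,\eta_s)$, where $\eta_s-Nq\xi_s$ is a constant vector of $V$. By (10), the derivative of $\langle\eta_s,y_0\rangle$ is bounded away from zero on bounded intervals. In particular $d(\zeta(s))>0$ for almost every $s$.

Apply Lemma 3 with $\epsilon=\lambda\beta/8$. Fix $M$, and put
$$J_t=\{s\in\operatorname{supp}\chi:\ a_tu_s\omega_0\in O,\ \ d(a_t\zeta(s))\le Me^{-3t}\}.$$
We claim that $|J_t|\to0$. Fix $Q$, and let $s,s'\in J_t$ satisfy $|s-s'|\le Qe^{-2t}$. For large $t$, (11) and the relative compactness of $O$ show that $\eta_s$ and $\eta_{s'}$ have the same nearest lattice vector $\gamma$.

The norm of $y_0$ at both base points is at most $e^t$. So $\langle\eta_s-\gamma,y_0\rangle$ and $\langle\eta_{s'}-\gamma,y_0\rangle$ are both $\ll Me^{-2t}$. Hence $|s-s'|\ll Me^{-2t}$, with a constant independent of $Q$. Thus $\limsup|J_t|\ll M/Q$, which proves the claim.

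Suppose $a_tu_s\omega_0\in O$ and $s\notin J_t$. For large $M$, (11) gives
$$\int_0^1\Delta\big(a_t\zeta(s+e^{-2t}r)\big)\,dr=\int_0^1\Delta\big(u_ra_t\zeta(s)\big)\,dr+O_\tau(1/M).$$
Now use (4), together with $|\Delta|\le1$ for the remaining $s$. The sets $O$ and $\{d<\delta\}$ are open, so along our sequence
$$\limsup\frac1T\int_0^T\!\!\int\chi(s)\,\Delta(a_t\zeta(s))\,ds\,dt\le4\epsilon-\lambda\beta+O_\tau(1/M).$$
This is negative for large $M$.

On the other hand, $\int_0^T\Delta(a_t\zeta(s))\,dt\ge-h(\zeta(s))-\tau$ for almost every $s$, by telescoping. Since $|\Delta|\le 1$, Fatou's lemma makes the lower limit nonnegative. This is a contradiction. ∎

### Conclusion

Let $p\ne0$. Almost every ergodic component of $\nu$ projects to $m$. By Theorem D and Lemma 6, $\nu$ is invariant under
$$\Phi_r(\omega,\xi)=(\omega,\xi+ry)\qquad\text{and}\qquad\Psi_r(\omega,\xi)=(\omega,\xi+rx).$$
Let $f^*$ be the conditional expectation of $\hat f$ on the $U$-invariant sets. We have
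$$u_{-r/\epsilon}\Psi_\epsilon u_{r/\epsilon}=\Psi_\epsilon\Phi_r .$$
Letting $\epsilon\to0$ shows that $f^*$ is $\Phi$-invariant. The flow $\Phi$ commutes with $U$. The $\Phi$-averages of $\hat f$ tend to zero in $L^1(\nu)$, since $y(v)>0$ in every term. Hence $f^*=0$.

For $p=0$ we work on $\mathcal M$ itself. Since $m$ is $U$-ergodic, $f^*=c\int f$.

We finish as in Forni's density-one argument [Fo2]. Put $\hat f_Q=Q^{-1}\int_0^Q\hat f\circ u_r\,dr$. By (11) and (F1), $\mu_t(\hat f)-\mu_t(\hat f_Q)\to0$.

The function $\hat f$ can be discontinuous only over surfaces with two parallel saddle connections that do not remain parallel nearby in $\mathcal M$. These surfaces form an $m$-null set. So $\hat f_Q$ is continuous $\nu$-almost everywhere. It is uniformly integrable by (F1). Along our sequence, therefore,
$$\limsup\frac1T\int_0^T|S(e^t)-f^*|\,dt\le\|\hat f_Q-f^*\|_{L^1(\nu)} .$$
The right side tends to zero as $Q\to\infty$. Since $\nu$ was an arbitrary limit, the average on the left tends to zero as $T\to\infty$.

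Now restore the original area and consider the measures
$$\Omega_R=R^{-2}\sum_v\delta_{(v/R,\ |v|\bmod1)}\qquad\text{on }\mathbb R^2\times\mathbb R/\mathbb Z .$$
Apply the preceding conclusion to all integer frequencies, to a countable dense family of pairs $(\chi,f_2)$, and to the four quarter-turns of the surface. Neighbourhoods of the origin are controlled by (F1). A diagonal argument gives a set $\mathcal T\subset[0,\infty)$ of density one such that
$$\Omega_{e^t}\longrightarrow c\,\mathrm{Leb}\otimes\mathrm{Leb}\quad\text{vaguely as }t\to\infty\text{ in }\mathcal T, \tag{12}$$
with $c$ rescaled according to the area.

Let $\mathcal N$ be the set of $N$ for which $\frac12\log N$ is within distance one of $\mathcal T$. It has logarithmic density one. Fix $\epsilon>0$. For large $N\in\mathcal N$, (12) places the set of the first $N$ saddle connections between the discs of radii $(1\pm\epsilon)\sqrt{N/(\pi c)}$. Applying (12) to these discs gives $D_N\to0$ along $\mathcal N$. Partial summation gives the logarithmic average in Theorem A. ∎

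## 7. Proof of Theorem B

Let $\omega_0$ be a Veech surface with Veech group $\Gamma_0$. We use three standard facts.

- Expanding horocycle arcs equidistribute in $G/\Gamma_0$.
- $L^{-2}\sum_v\delta_{v/L}\to c\,\mathrm{Leb}$ as $L\to\infty$ [V].
- Cross products of nonparallel saddle connections are bounded away from zero [SW].

Each $h\in\Gamma_0$ is the derivative of an affine automorphism. This automorphism acts on $H_1(X,\Sigma;\mathbb Z)$ by an integer matrix $\hat h$, of norm $O(\|h\|)$ by (1). Since holonomy intertwines the two actions, $h$ is a fixed linear function of $\hat h$.

It suffices to show that $S(R)\to0$ for $p\ne0$, since (12) then holds with no exceptional times. Fix large parameters $n$ and $Y$. In (8), take $f_1$ supported in $[-n,n]$ with $f_1\le 1/n$, and define $t$ by $R=Ye^{4t}$. Put $Y_s=pY/(2(1+s^2)^{3/2})$. By (9),
$$|S(R)|\le\int\chi(s)\,\Theta_L(a_tu_s,Y_s)\,ds+o(1),$$
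where
$$\Theta_L(g,Y)=\sup_{\xi\in(\mathbb R^2)^*}\Big|L^{-2}\sum_vf(gv/L)\,e\big(\xi(v)+Y\psi(gv/L)\big)\Big|.$$
This depends on $g$ only through $g\Gamma_0$. Distinct contributing slopes are $\gg L^{-2}$ apart, and each direction has boundedly many saddle connections. So $\Theta_L$ is uniformly bounded.

Choose $0\le\kappa\in C_c(G)$ such that $\bar\kappa(g)=\sum_{h\in\Gamma_0}\kappa(gh)$ is at most one and has mean greater than $1-\epsilon$. For $w=(w_1,w_2)$, let $u(w)=u_{-w_1/w_2}$. Insert the weight $\bar\kappa(u(gv)g)$ into the sum. As $L\to\infty$, the resulting error is at most
$$c\int f(w)\big(1-\bar\kappa(u(w)g)\big)\,dw+o(1),$$
locally uniformly in $g$. The integral has mean $O(\epsilon)$ over $G/\Gamma_0$.

In the weighted sum, substitute $v=hw$ in the term belonging to $h$. Put
$$b_h(w)=f(ghw)\,\kappa\big(u(ghw)gh\big).$$
Take the sum over $w$ outside the modulus. As $L\to\infty$, the weighted sum is at most $\Xi(g,Y)+o(1)$, locally uniformly, where
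$$\Xi(g,Y)=c\int_{\mathbb R^2}\sup_\vartheta\Big|\sum_hb_h(w)\,e\big(\vartheta(h)+Y\psi(ghw)\big)\Big|\,dw .$$
Here $\vartheta$ ranges over the linear forms on $2\times2$ matrices. The function $\Xi$ is bounded and continuous. Equidistribution gives
$$\limsup_{R\to\infty}|S(R)|\le O(\epsilon)+\int\chi(s)\int_{G/\Gamma_0}\Xi(g,Y_s)\,dg\,ds. \tag{13}$$

If $b_h\neq0$, then $gh\in u_{[-n,n]}\operatorname{supp}\kappa$. So only $O_\kappa(n)$ elements $h$ contribute. After changing the representative of $g\Gamma_0$, they all have norm $O_\kappa(n)$. Also $|b_h|\ll1/n$, and $b_h$ is supported in $|w|\ll_\kappa1$.

For almost every $g$, the rational functions $w\mapsto\psi(ghw)$, with $h$ taken up to sign, have distinct polar lines. They are therefore linearly independent. They are also homogeneous of degree one. By the Riemann–Lebesgue lemma along rays, the phases $e(Y\psi(ghw))$ converge jointly in distribution, as $|Y|\to\infty$, to independent uniform phases $\varepsilon_h$ that are independent of $w$. For each $w$, at most one of $h$ and $-h$ contributes.

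The supremum over $\vartheta$ is at most the supremum norm of a trigonometric polynomial with frequencies $\hat h$. It has a fixed number of variables and degree $O_\kappa(n)$. The Salem–Zygmund inequality [K, Chapter 6] gives
$$\mathbb E\sup_\vartheta\Big|\sum_hb_h(w)\,\varepsilon_h\,e(\vartheta(h))\Big|\ll_\kappa\Big(\log n\sum_h|b_h(w)|^2\Big)^{1/2}\ll_\kappa\sqrt{\frac{\log n}{n}} .$$
In (13), let $Y\to\infty$, then $n\to\infty$, then $\epsilon\to0$. ∎

## 8. Proof of Theorem C

Restrict $g$ to a bounded subset of $G$. All integrals in $g$ carry a smooth cutoff equal to one near this subset. Fix an integer $p\ne0$. Let $\Lambda_R$ be the set of saddle connections of $\omega$ of length at most $R$. Put $\rho(v,v')=\min_\pm|v\pm v'|$.

We first prove that
$$\sum_{v,v'\in\Lambda_R}\frac1{1+\rho(v,v')}\ll_\epsilon R^{3+\epsilon}. \tag{14}$$
Let $n_Q(\theta)$ count the saddle connections of length at most $2$ on $a_{\log Q}r_\theta\omega$. This surface has systole $\gg1/Q$, so (F1) gives $\int n_Q^2\ll Q^\epsilon$. Each $v\in\Lambda_Q$ is counted on an arc of length $Q^{-2}$ about the angle that makes $v$ vertical.

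Cut the circle into arcs of length $\beta\ge1/Q$ and apply Cauchy–Schwarz on each. This shows that $O(Q^{4+\epsilon}\beta)$ pairs in $\Lambda_Q$ span lines meeting at angle at most $\beta$. Also $\rho\gg Q\beta$ when the longer vector has length $\asymp Q$ and the angle is $\asymp\beta$. Summing over dyadic $Q$ and $\beta$ proves (14).

The gradient of $g\mapsto|gv|$ in the symmetric traceless directions is $|gv|e^{2i\arg gv}$. So the gradient of $|gv|-|gv'|$ has size $\asymp\rho(v,v')$. Its second derivatives are $O(\rho(v,v'))$, because those of $|gv|$ are even Lipschitz functions of $v$. Integration by parts gives, for $|\alpha|\ge1/2$,
$$\int e\big(\alpha(|gv|-|gv'|)\big)\,dg\ll\frac1{1+\rho(v,v')}.$$
The same bound holds for the volume of the set where $\big||gv|-|gv'|\big|\le1$.

Put $Z(g,\alpha)=\sum_{v\in\Lambda_R}e(\alpha|gv|)$. Let $A_R(g)^2$ be the number of pairs in $\Lambda_R$ with $\big||gv|-|gv'|\big|\le1$. By (14), both $A_R$ and $Z(\cdot,\alpha)$, for $|\alpha|\ge 1/2$, have mean square $O(R^{3+\epsilon})$.

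Order $\Lambda_R$ by $|gv|$, and let $M_R(g)$ be the largest modulus of a partial sum of $e(p|gv|)$. A unit interval contains at most $A_R(g)$ of the values $|gv|$. Smooth the cutoff defining a partial sum with a Schwartz function whose Fourier transform is supported in $[-\frac12,\frac12]$. This gives
$$M_R(g)\ll A_R(g)+\int_{-1/2}^{1/2}|Z(g,p+\alpha)|\min(R,|\alpha|^{-1})\,d\alpha .$$
Hence $\int(M_R+A_R)^2\,dg\ll R^{3+\epsilon}$.

If $g'$ is within $R^{-1-\epsilon}$ of $g$, then
$$M_R(g)\le M_R(g')+O(A_R(g'))+O(R^{2-\epsilon}).$$
So if $M_R(g)\ge R^{2-\epsilon/2}$ and $R$ is large, then $M_R+A_R\gg R^{2-\epsilon/2}$ throughout that ball. By Chebyshev's inequality, the set $\{M_R\ge R^{2-\epsilon/2}\}$ is covered by $O(R^{2+5\epsilon})$ balls of radius $O(R^{-1-\epsilon})$.

By (F1), the first $N$ saddle connections of $g\omega$ form an initial segment of $\Lambda_R$ for a dyadic $R\asymp\sqrt N$. If Weyl's criterion fails for $g\omega$ at frequency $p$, then $g$ belongs to the above set for infinitely many dyadic $R$. Such $g$ form a set of Hausdorff dimension at most $2+5\epsilon$. Let $\epsilon\to0$, and take the countable union over $p$ and over bounded subsets of $G$. ∎
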